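# Sampling colourings of $G(n,d/n)$ in near-linear time up to the reconstruction threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm for approximately uniform $k$-colouring of $G(n,d/n)$ with running time $n(\log n)^{O(1)}$. It works for every $k\ge3$ and every $d$ below the reconstruction threshold of the Poisson tree. With probability $1-n^{-\Omega(1)}$ over the graph, its output is within total variation distance $n^{-\Omega(1)}$ of the Gibbs distribution. The best previous algorithm needs large $d$, $k\ge d/\log d$, and time $n^{3/2+o_d(1)}$.

The algorithm inserts large batches of edges that the current colouring already satisfies. It then runs a local dynamics until the colouring has forgotten which edges were refused. The analysis uses polynomial interpolation in $n^{-1/2}$ to follow this dynamics long after its range of dependence has covered the graph.

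**Key words:** random colouring, sparse random graph, reconstruction, polynomial method.

## 1 Introduction

*Throughout, $k\ge3$ and $d>0$ are fixed, and $G(n,d/n)$ is the binomial random graph on $[n]$ with edge probability $d/n$.*

The *Gibbs distribution* $\mu_G$ is the uniform distribution on the proper $k$-colourings of a graph $G$. We study for which $d$ and $k$, and how quickly, it can be sampled on a typical instance of $G(n,d/n)$.

One line of work analyses Markov chains. Efthymiou, Hayes, Štefankovič and Vigoda [9] proved rapid mixing for $k$ above roughly $1.763d$. Li and Yang [15] and Schiller [18] reached $k=(1+o_d(1))d$.

A second line builds the graph edge by edge and repairs the colouring along the way. Efthymiou [7] showed that, for large $d$ and $k\ge(1+\epsilon)d$, this gives error $n^{-\Omega(1)}$ in time $O(n^2)$, with probability $1-n^{-\Omega(1)}$ over the graph. He later covered all $k>d+1$ [8]. Galanis and Zhang [11] went beyond the uniqueness threshold. For large $d$ and $k\ge d/\log d$, they obtain error $n^{-\omega(1)}$ in expected time $n^{8/5}$, which can be sharpened to $n^{3/2+o_d(1)}$. On random *regular* graphs, Galanis, Štefankovič and Zhang [10] cover the strict non-reconstruction regime in time $n^2(\log n)^{O(1)}$.

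We extend the theorem of [7] to the exact reconstruction threshold, for every $k$, and make the running time optimal up to logarithmic factors. Our algorithm never repairs an edge. This lets it handle $n/(\log n)^{O(1)}$ edges at a time.

**Definition 1.** Colour a rooted tree $T$ uniformly at random. Let $p_q$ be the conditional probability that the root has colour $q$, given the colours at level $\ell$, and put $y_\ell(T)=\mathbb E[k\sum_qp_q^2-1]$. Let $T_d$ be the Galton–Watson tree with Poisson$(d)$ offspring. The *reconstruction threshold* is
$$d_{\rm rec}(k)=\sup\{d:\ \mathbb E\,y_\ell(T_d)\to0\text{ as }\ell\to\infty\}.$$

Passing to a rooted subtree cannot increase $y_\ell$, so the convergence holds for all $d<d_{\rm rec}(k)$. The Kesten–Stigum bound [14] states that $d_{\rm rec}(k)\le(k-1)^2$.

**Theorem 1.** *Let $k\ge3$ and $d<d_{\rm rec}(k)$. There is $c>0$ such that, with probability at least $1-n^{-c}$ over $G=G(n,d/n)$, the graph is $k$-colourable and the law $\hat\mu$ of the output of our algorithm satisfies*
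$$\|\hat\mu-\mu_G\|_{\rm TV}\le n^{-c}.$$

**Theorem 2.** *On graphs with $O(n)$ edges, the algorithm runs in time $O(n\log^Cn)$, where $C=C(d,k)$.*

Both theorems are proved in Section 5.

**Remark 1.** Sly [19] proved that $d_{\rm rec}(k)\ge k(\log k+\log\log k+1-\log2-o(1))$, so the range of [11] is included. For $k=3$, the preprint [17] gives $d_{\rm rec}=4$. No efficient algorithm is known even to find a colouring when $d\ge(1+\epsilon)k\log k$ and $k$ is large; see [1].

**Remarks on the accuracy.** Our error has the same form as that in [7]. It is weaker than the $n^{-\omega(1)}$ of [10, 11], and we leave open whether that accuracy is possible in near-linear time. The exponent $C$ is large and has not been optimised.

**Earlier ideas that we use.** Edge insertion comes from [7], and updates of balls of radius $O(\log\log n)$ are used in [10]. Section 7 adapts the polynomial method that Chen, Garza-Vargas, Tropp and van Handel [5, 6] developed for random matrices. Lemma 9 follows an argument of Martinelli, Sinclair and Weitz [16], and Lemma 8(a) is a linearisation of the kind used in [13, 19]. Short cycles are treated by a quantitative form of small subgraph conditioning [12], which was applied to colourings in [3].

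**Notation.** Put $\theta=-1/(k-1)$, so that $d\theta^2<1$. Fix $e_1,\dots,e_k\in\mathbb R^{k-1}$ with $\langle e_q,e_{q'}\rangle=k\mathbf 1\{q=q'\}-1$. A uniformly chosen $e_q$ has mean $0$ and covariance $I$. For assignments $\sigma,\tau$ on $N$ vertices, write
$$x_v=x_v(\sigma)=e_{\sigma_v},\qquad m(\sigma)=N^{-1/2}\sum_vx_v(\sigma),\qquad Y(\sigma,\tau)=N^{-1/2}\sum_vx_v(\sigma)x_v(\tau)^{\top}.$$
The Euclidean and Frobenius norms are both written $|\cdot|$, and $\mu(f)$ is the mean of $f$ under $\mu$. The positive constants $c,C$ depend only on $d,k$ and may change from line to line. We assume that $n$ is large.

## 2 Basic Description

We first describe the local dynamics. It has a *scale* $\ell$, and we put $B=A^\ell$, where the integer $A=A(d,k)\ge2$ is specified in Section 8.

A vertex $u$ is *active* if the ball ${\rm Ball}(u,2\ell)$ induces a tree and the degrees in ${\rm Ball}(u,4\ell)$ sum to less than $B$. In that case we call ${\rm Ball}(u,2\ell)$ a *block*. A block and its neighbours together have at most $B$ vertices. Every vertex $v$ lies in at most $B$ blocks: if it lies in the block of $u$, then all relevant centres belong to ${\rm Ball}(v,2\ell)\subseteq{\rm Ball}(u,4\ell)$.

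The procedure ${\tt Mix}_\ell$ runs in continuous time for time $B$. At rate one, each block is recoloured uniformly, conditional on the colours outside it. If $\Pi_u$ is the conditional expectation for the block of $u$, the transition operator is
$$\exp(B\mathcal L),\qquad \mathcal L=\sum_{u\text{ active}}(\Pi_u-1).$$
It is reversible with respect to $\mu_G$.

The algorithm uses the parameters
$$\ell_1=\lceil C_1\log\log n\rceil,\quad \ell_2=\lceil C_2\log\log n\rceil,\quad \eta=(\log n)^{-C_3},\quad r=\lceil4\eta^{-1}\log n\rceil,$$
where $C_1,C_2,C_3$ are large constants, chosen in this order. We write $B_i=A^{\ell_i}$, and $K_i$ for the operator of ${\tt Mix}_{\ell_i}$. Let
$$b_j=\frac{\eta d}{k}\Big(1-\eta+\frac\eta k\Big)^j,\qquad d_j=(k-1)\sum_{i<j}b_i\le d.$$
One *trial* on input $G$ is as follows.

**Set up.** Let $G_0$ have no edges, choose $\sigma\in[k]^n$ uniformly, and declare all edges of $G$ *pending*.

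**Update.** For $j=0,\dots,r-1$, perform the following round.

1. *Try* each pending edge independently with probability $\eta$.
2. Add the tried edges that are bichromatic under $\sigma$ to $G_j$, obtaining $G_{j+1}$. The other tried edges are *refused*. They form the graph $H_j$ and remain pending.
3. Abandon the trial with probability $1-\exp(-b_j|m(\sigma)|^2/2)$.
4. Apply ${\tt Mix}_{\ell_1}$ and then ${\tt Mix}_{\ell_2}$ to $\sigma$ on $G_{j+1}$.

The trial *succeeds* if it is not abandoned and $G_r=G$. The algorithm makes up to $\lceil\log^2n\rceil$ independent trials and outputs the colouring of the first successful one.

Suppose that a round starts with a uniform colouring. After step 2, the colouring is uniform on $G_{j+1}$, conditioned on the edges of $H_j$ being monochromatic. Step 3 normalises the likelihood of this condition, and step 4 erases it. Erasing is possible because $H_j$ is a random set of pairs that the dynamics does not see.

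## 3 The setting for the analysis of the algorithm

Let $\mathcal G(N,a)$ be the multigraph on $[N]$ in which each ordered pair $(u,v)$, including $u=v$, independently produces Poisson$(a/2N)$ undirected edges. For a multigraph $G$, set
$$\zeta_G(\sigma)=k^{-N}\prod_{uv\in E(G)}(1+\theta\langle x_u,x_v\rangle),\qquad Z(G)=\sum_\sigma\zeta_G(\sigma).$$
An edge contributes $k/(k-1)$ if it is bichromatic and $0$ otherwise. Hence $\zeta_G=Z(G)\mu_G$.

The *planted law* $\mathcal P_{N,a}$ gives the pair $(G,\sigma)$ probability $\Pr[\mathcal G(N,a)=G]\,\zeta_G(\sigma)/\kappa_N$, where $\kappa_N=\kappa_N(a)=\mathbb EZ(\mathcal G(N,a))$. Given $G$, the planted colouring has law $\mu_G$. All our estimates are uniform in $a\in[0,d]$.

We also use a simpler law $\mathcal P^\circ_{N,a}$. Choose a uniform $\sigma\in[k]^N$ and an independent $U\sim\mathcal G(N,ak/(k-1))$, and let $G$ consist of the bichromatic edges of $U$. The formula for the density of one Poisson process with respect to another gives
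$$\kappa_N\,\mathcal P_{N,a}=e^{a\theta|m(\sigma)|^2/2}\,\mathcal P^\circ_{N,a}.\tag{1}$$
In particular, $e^{-d/2}\le\kappa_N\le1$, by Jensen's inequality and $\theta<0$.

The central estimate concerns the overlap of two runs from the same colouring.

**Theorem 3.** *Let $(G,\sigma)\sim\mathcal P_{n,a}$. Obtain $\tau$ and $\tau'$ independently from $\sigma$, each by ${\tt Mix}_{\ell_2}$ followed by ${\tt Mix}_{\ell_1}$. For $0\le b\le\eta d$,*
$$\mathbb E\exp\Big(\frac b2|Y(\tau,\tau')|^2\Big)\le\Big(1-\frac b{1-a\theta^2}\Big)^{-(k-1)^2/2}+n^{-1/7}.$$

The proof appears in Section 6.

## 4 Updating Colourings

Let $H\sim\mathcal G(n,b)$ represent the refused edges, and define
$$F_H(\sigma)=e^{-b|m(\sigma)|^2/2}\prod_{uv\in E(H)}(1+\langle x_u,x_v\rangle),\qquad W=K_2K_1F_H.$$
By reversibility, step 4 takes the measure $F_H\mu_G$ to $W\mu_G$. As a function of $H$, the quantity $F_H(\sigma)$ is the density of the Poisson process with intensities $\frac b{2n}(1+\langle x_u,x_v\rangle)$. The exponential formula for Poisson processes gives
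$$\mathbb E_H[F_H(\tau)F_H(\tau')]=\exp\big(b|Y(\tau,\tau')|^2/2\big).\tag{2}$$
Thus Theorem 3 bounds $\mathbb E\mu_G(W^2)$. We will see that short cycles account for almost all of this second moment, so $W$ hardly depends on the colouring.

A cycle is *short* if its length is at most $L=\lfloor c_0\log n\rfloor$, for a small constant $c_0$. Loops and double edges count as cycles. With products over short cycles $\Gamma$, put
$$Z^*(G)=\exp\Big(-\frac{k-1}2\sum_{l\le L}\frac{(a\theta)^l}l\Big)\prod_{\Gamma\subseteq G}\big(1+(k-1)\theta^{|\Gamma|}\big),$$
$$W^*=\exp\Big(-\frac{k-1}2\sum_{l\le L}\frac{(a\theta+b)^l-(a\theta)^l}l\Big)\prod_{\Gamma\subseteq G\cup H,\ \Gamma\not\subseteq G}\big(1+(k-1)\theta^{|E(\Gamma)\cap E(G)|}\big).$$

**Theorem 4.** *Let $G$ come from $\mathcal P_{n,a}$ and let $H\sim\mathcal G(n,b)$ be independent, with $b\le\eta d$. Then $\mathbb E\mu_G(W^2)\le2$. Moreover, with probability at least $1-n^{-c}$,*
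$$\mu_G(|W-W^*|)\le n^{-c}W^*.\tag{3}$$

**Proposition 1.** *Under both $\mathcal G(n,a)$ and $\mathcal P_{n,a}$, with probability at least $1-n^{-c}$,*
$$|Z(G)-\kappa_nZ^*(G)|\le n^{-c}\kappa_nZ^*(G).\tag{4}$$

**Lemma 1.** *Let $G\sim\mathcal G(n,a)$. For $t\ge1$, we have $\Pr[0<Z^*(G)<1/t]\le C/t+n^{-1/4}$. For each fixed $\delta>0$, with probability $1-n^{-\Omega(1)}$ the short cycles are edge-disjoint and $\sum_\Gamma\theta^{2|\Gamma|}\le\delta\log n$.*

These three results are proved in Section 9.

## 5 Random Colouring $G(n,d/n)$

We analyse the input $G\sim\mathcal G(n,d)$. It is simple with probability bounded away from zero. Conditional on this, it is $G(n,d/(n+d))$, which is at total variation distance $O(n^{-1/2})$ from $G(n,d/n)$. It therefore suffices to treat simple inputs outside a set of probability $n^{-\Omega(1)}$.

The *history* of a trial records $G$ and the edges tried and refused in each round. Let $Q$ be the reference law on histories in which nothing is abandoned and each tried edge is refused independently with probability $1/k$. By Poisson thinning, under $Q$ the graphs $G_{j+1}\sim\mathcal G(n,d_{j+1})$ and $H_j\sim\mathcal G(n,b_j)$ are independent.

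Let $W_j,W_j^*$ be the quantities of Section 4 for this pair. Put
$$\bar W_j=\mu_{G_{j+1}}(W_j),\qquad \Lambda_j=\prod_{i<j}W_i^*,\qquad D_j=Z^*(G_j)\Lambda_j.$$
Here $Z^*(G_j)$ is taken with $a=d_j$, and $\bar W_j=0$ if $G_{j+1}$ is not colourable.

**Lemma 2.** *If $G$ is simple and its short cycles are edge-disjoint, then*
$$\mathbb E_Q[D_j\mid G]=1,\qquad \mathbb E_Q[D_j^2\mid G]\le\exp\Big(8k^3\sum_\Gamma\theta^{2|\Gamma|}\Big).$$

The proof appears in Section 9.2.

### 5.1 Proof of Theorem 1

In the *ideal* trial, step 4 is replaced by a fresh sample from $\mu_{G_{j+1}}$. Conditional on success, this trial outputs exactly $\mu_G$.

Fix the history before round $j$ of the ideal trial, and fix the tried edges. Consider the event that the current colouring is $\sigma$, that exactly $H_j$ is refused, and that step 3 is survived. Its probability, divided by the $Q$-probability of refusing $H_j$, equals
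$$\frac{Z(G_{j+1})}{Z(G_j)}\,\mu_{G_{j+1}}(\sigma)F_{H_j}(\sigma).\tag{5}$$
Hence the law of the history, restricted to survival of the first $j$ rounds, has $Q$-density
$$R_j=Z(G_j)\prod_{i<j}\bar W_i.$$

Choose $\epsilon\le1/64$ so that Theorem 4 and Proposition 1 hold with $c=16\epsilon$. Let $\mathfrak X$ be the set of simple graphs with edge-disjoint short cycles for which the bound in Lemma 2 is at most $n^\epsilon$. By Lemma 1, it suffices to consider $G\in\mathfrak X$.

Call round $j$ *accurate* if $G_{j+1}$ is colourable and (3) and (4) hold for $(G_{j+1},H_j)$. Let $\mathcal B_j$ be the complementary event. Theorem 4 and Proposition 1 give
$$\mathbb E_Q[Z(G_{j+1});\mathcal B_j]\le2n^{-16\epsilon},\qquad \mathbb E_Q[Z(G_{j+1})\bar W_j^2]\le2.\tag{6}$$
For simple graphs $Z^*>0$. By Lemma 1 and Proposition 1, we therefore have $Z(G_{j+1})\ge n^{-8\epsilon}$ on $\mathfrak X$, except with $Q$-probability $Cn^{-8\epsilon}$. Together with (6), this yields
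$$Q(\mathfrak X\cap\mathcal B_j)\le Cn^{-8\epsilon}.\tag{7}$$
If the first $j$ rounds are accurate, then, since $r$ is polylogarithmic,
$$\prod_{i<j}\bar W_i\le2\Lambda_j,\qquad \tfrac12e^{-d/2}D_j\le R_j\le2D_j.\tag{8}$$

*Inaccurate rounds are rare in the ideal trial.* The probability that $G\in\mathfrak X$, that round $j$ is survived, and that it is the first inaccurate round is at most
$$2\,\mathbb E_Q[D_j;\mathfrak X,\Lambda_j>n^{4\epsilon}]+2n^{4\epsilon}\,\mathbb E_Q[Z(G_{j+1})\bar W_j;\mathcal B_j].$$
If $\Lambda_j>n^{4\epsilon}$, then $D_j>n^{2\epsilon}$ or $Z^*(G_j)<n^{-2\epsilon}$. By Lemmas 1 and 2, this has $Q$-probability at most $Cn^{-2\epsilon}$ on $\mathfrak X$. Cauchy–Schwarz and Lemma 2 then bound the first term by $Cn^{-\epsilon/2}$. Cauchy–Schwarz and (6) bound the second by $4n^{-4\epsilon}$.

*The real trial is close to the ideal one.* Suppose that the rounds before $j$ are ideal and round $j$ is real. By (5), given the history and survival, the resulting colouring has law $(W_j/\bar W_j)\mu_{G_{j+1}}$. In an accurate round, this is within $4n^{-16\epsilon}$ of $\mu_{G_{j+1}}$.

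Let ${\rm err}(G)$ be the total variation distance between the outcomes of the real and ideal trials on $G$. Replacing the real rounds by ideal ones, one at a time from the first, gives
$$\mathbb E[{\rm err}(G);\mathfrak X]\le Crn^{-\epsilon/2}.$$
Thus ${\rm err}(G)\le n^{-\epsilon/4}$ outside a subset of $\mathfrak X$ of probability $n^{-\Omega(1)}$.

*A trial succeeds with constant probability.* Let $\mathcal S$ be the event that all rounds are accurate and no edge is pending at the end. Under $Q$, an edge remains pending with probability at most $(1-2\eta/3)^r\le n^{-2}$. By (7) and Markov's inequality, $Q(\mathcal S^c\mid G)\le n^{-3\epsilon}$ outside a subset of $\mathfrak X$ of probability $n^{-\Omega(1)}$.

For the remaining graphs, Lemma 2 and Cauchy–Schwarz give $\mathbb E_Q[D_r;\mathcal S\mid G]\ge1-n^{-\epsilon}$. By (8), the ideal trial succeeds with probability at least $e^{-d/2}/3$. In particular, $G$ is colourable.

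It follows that the real trial succeeds with probability bounded away from zero, and that its output given success is within $Cn^{-\epsilon/4}$ of $\mu_G$. The probability that every trial fails is $n^{-\omega(1)}$. ◊

### 5.2 Proof of Theorem 2

Activity is tested by a breadth-first search that stops after $B$ edges. A block is a tree, so dynamic programming recolours it in time $B^{O(1)}$. We may stop a run of ${\tt Mix}$ if some block is updated more than $2B$ times, an event of probability at most $ne^{-B/3}$. We may also make all random choices with polylogarithmic precision. Since $B_1\ge\log^2n$ for large $C_1$, these changes affect the output law by at most $1/n$. Each round then costs $n(\log n)^{O(1)}$, and there are at most $r\lceil\log^2n\rceil$ rounds. ◊

## 6 Proof of Theorem 3

We use three results. The first says that the dynamics is approximately local.

**Lemma 3.** *For every $\lambda>1$ there is $C_\lambda$ with the following property. Take any graph and proper colouring, and make at most two consecutive runs of ${\tt Mix}$ at scales at most $\ell$. If $\rho\ge B^{C_\lambda}$, then with probability at least $1-\lambda^{-\rho}$ the final colour of $v$ is determined by the graph, the initial colours and the random choices within distance $\rho$ of $v$.*

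The proof is in Section 9.3. The lemma also defines the dynamics on infinite, locally finite trees, as the limit of the dynamics on their truncations.

Consider the following *experiment*. From $\sigma$, obtain $\sigma^1,\sigma^2$ by independent runs of ${\tt Mix}_{\ell_2}$. From each $\sigma^i$, obtain $\sigma^{i1},\sigma^{i2}$ by independent runs of ${\tt Mix}_{\ell_1}$. For $g:[k]^4\to\mathbb R$, let $g_v=g(\sigma_v^{11},\sigma_v^{12},\sigma_v^{21},\sigma_v^{22})$. Let $\bar g$ be the mean of $g_o$ when the experiment starts from a uniform colouring of $T_a$, whose root is $o$. Under $\mathcal P_{N,a}$, put
$$S_g=N^{-1/2}\sum_v(g_v-\bar g).$$
The scales are held fixed as $N$ varies.

**Proposition 2.** *There is a centred Gaussian family $(\Xi_g)$ such that, for all $N,s\ge1$ and all $g_1,\dots,g_s$ bounded by $1$,*
$$\Big|\mathbb E\prod_i\Xi_{g_i}\Big|\le(B_2^C\sqrt s)^s,\qquad \Big|\mathbb E\prod_iS_{g_i}-\mathbb E\prod_i\Xi_{g_i}\Big|\le\frac{(B_2^C\sqrt s)^s}{\sqrt N}.$$

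**Proposition 3.** *Let $\ell$ be large, let $K$ be the operator of ${\tt Mix}_\ell$ on $T=T_a$, and let $T^\rho$ consist of the levels $0,\dots,\rho$.*

*(a) If the functions $f_v$, $v\in T^\rho$, are bounded by $1$ and determined by $T^\rho$ and its colouring, then*
$$\mathbb E\sum_{v\in T^\rho}{\rm Var}_{\mu_T}(Kf_v)\le\exp(C\rho-B^c).$$

*(b) For any function $f$ of $T$ and its colouring with $|f|\le1$,*
$$\mathbb E\sum_{v\in T^\rho}|\mu_T(fx_v)|^2\le CB^2\,\mathbb E\mu_T(f^2)+\exp(C\rho-B^c).$$

The propositions are proved in Sections 7 and 8.

**Proof of Theorem 3.** Write $B=B_2$ and $Y=Y(\sigma^{11},\sigma^{21})$, and put
$$f_v=K_1x_v,\qquad \Sigma_{uv}=K_1(x_ux_v^\top)-f_uf_v^\top.$$
By Proposition 3(a) with $\rho=0$, we can choose $C_1$ so that
$$\mathbb E\mu_T(|f_o|^2)\le n^{-3}.\tag{9}$$
The entries of $Y$ have the form $S_g+\sqrt n\,\bar g$, and $|\bar g|\le n^{-3}$ by (9). Removing these means changes $|Y|^2$ by $O(n^{-2})$.

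Let $\Xi$ be the corresponding Gaussian matrix. Expand the exponential and apply Proposition 2. For large $C_3$, the series $\sum_s(bB^Cs)^s/s!$ is bounded, and so
$$\mathbb Ee^{b|Y|^2/2}=\mathbb Ee^{b|\Xi|^2/2}+O(n^{-1/2}).$$
The Gaussian expectation equals $\det(I-b\,{\rm Cov}\,\Xi)^{-1/2}$. By Proposition 2 with $s=2$, it remains to prove that, for every matrix $M$ with $|M|=1$,
$$\mathbb E\langle Y,M\rangle^2=(1-a\theta^2)^{-1}+O(B^Cn^{-1/6}).\tag{10}$$

*Step 1: removing the conditional means.* Let $\mathsf q(X)={\rm tr}(MXM^\top X^\top)$. The associated bilinear form has norm at most $1$, and $\mathsf q(I)=1$. Put $X_{uv}=K_2K_1(x_ux_v^\top)$. Conditional independence of the two branches gives
$$\mathbb E\langle Y,M\rangle^2=\frac1n\sum_{u,v}\mathbb E\,\mathsf q(X_{uv}),\qquad \frac1n\sum_{u,v}\mathbb E|X_{uv}|^2=\mathbb E({\rm tr}\,Y)^2\le B^C.$$

The nonnegative variable $V=\sum_v|f_v(\sigma^1)|^2$ is the conditional mean of $\sum_v\langle x_v(\sigma^{11}),x_v(\sigma^{12})\rangle$ given $G,\sigma^1$. Proposition 2 with $s=1$ and $s=4$, together with (9), gives $\mathbb EV\le B^C$ and $\mathbb EV^4\le B^Cn^2$. By Hölder's inequality,
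$$\frac1n\sum_{u,v}\mathbb E|f_uf_v^\top|^2=\frac{\mathbb EV^2}n\le\frac{(\mathbb EV)^{2/3}(\mathbb EV^4)^{1/3}}n\le B^Cn^{-1/3}.$$
Since $K_2$ is an $L^2$ contraction, we obtain
$$\mathbb E\langle Y,M\rangle^2=\frac1n\sum_{u,v}\mathbb E\,\mathsf q(K_2\Sigma_{uv})+O(B^Cn^{-1/6}).\tag{11}$$

*Step 2: passing to the tree.* At every size $N$, the main term in (11) equals $\mathbb ES_g^2$, where
$$g_v=\tfrac12\big(x_v(\sigma^{11})-x_v(\sigma^{12})\big)^\top M\big(x_v(\sigma^{21})-x_v(\sigma^{22})\big),\qquad \bar g=0.$$
By Proposition 2, its value at $N=n$ is within $B^Cn^{-1/2}$ of its limit as $N\to\infty$.

Put $\lambda=2d+2$ and $\rho=B_1^C$, with $C$ large. By Lemma 3, on every graph $|\Sigma_{uv}|\le C\lambda^{-{\rm dist}(u,v)}$ whenever ${\rm dist}(u,v)>\rho$. The planted model converges locally to $T_a$ with a uniform colouring, and its balls are dominated in size by those of a Poisson$(2d)$ tree. Hence the limit is
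$$\mathbb E\sum_{v\in T}\mu_T\big(\mathsf q(K_2\Sigma_{ov})\big).\tag{12}$$

*Step 3: evaluating the limit.* Write $|v|$ for the level of $v$. By reversibility,
$$\mu_T(\Sigma_{ov})=\theta^{|v|}I-\mu_T\big((K_1f_o)x_v^\top\big).\tag{13}$$
For $|v|\le\rho$, Lemma 3 shows that $\Sigma_{ov}$ is uniformly within $C\lambda^{-\rho}$ of a function of $T^{2\rho}$ and its colouring. Choose $C_2$ so that the term $\exp(2C\rho-B_2^c)$ in Proposition 3 is at most $n^{-3}$.

For $|v|\le\rho$, part (a) lets us replace $K_2\Sigma_{ov}$ by its mean. Part (b), with (9), controls the last term of (13). The vertices with $|v|>\rho$ contribute $n^{-\omega(1)}$, because $d\theta^2<1$ and $\rho\ge\log^2n$. Altogether,
$$\mathbb E\sum_v\mu_T\big(|K_2\Sigma_{ov}-\theta^{|v|}I|^2\big)\le n^{-2}.$$
Thus (12) equals $\sum_{j\ge0}(a\theta^2)^j+O(1/n)$, which proves (10). ◊

## 7 Proof of Proposition 2

Write $B=B_2$. The dynamics depends on a number of vertices that is exponential in its running time. Its Taylor coefficients in time, however, are sums of terms that each inspect few vertices. We use this to obtain an expansion in $N^{-1/2}$.

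An *exploration* is a procedure that is given vertices $v_1,\dots,v_s$ and their colours. It may *query* a vertex it has seen. It then receives the incident edges, in random order, with the colours of their endpoints. It uses vertex names only to recognise vertices seen earlier, and it outputs a number in $[-1,1]$.

**Lemma 4.** *There is $t_0\in(0,1-B^{-C}]$ with the following property. Let $\Phi$, with $|\Phi|\le1$, be a function of the four final colours of each of $v_1,\dots,v_s$. There are functions $\Psi_j$ such that, for every finite colourable $G$ and for the experiment started from $\mu_G$,*
$$\mathbb E\Phi=\sum_{j\ge0}t_0^j\mu_G(\Psi_j),\qquad |\mu_G(\Psi_j)|\le C^s.$$
*Each $\Psi_j$ is a linear combination of explorations with at most $4B^3(s+j)$ queries. The coefficients do not depend on $G$, and their absolute values sum to at most $C^{s+j}$. The same holds if the runs at scale $\ell_1$ are omitted.*

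**Lemma 5.** *Let $\psi$ be the output of an exploration with at most $p$ queries, where $p\ge\max(s,1)$. Run it under $\mathcal P_{N,a}$ from independent uniform vertices. There are numbers $\alpha_i$ such that, for all $N\ge1$ and $J\ge0$,*
$$\Big|\kappa_N\mathbb E\psi-\sum_{i<J}\alpha_iN^{-i/2}\Big|\le C^p\Big(\frac{C(p+J)}N\Big)^{J/2}.$$
*In particular, $|\alpha_i|\le C^p(C(p+i))^{i/2}$.*

**Lemma 6.** *Let $1\le J\le D$ and $C_0\ge1$. Suppose that $|f(N)|\le1$ for all $N\ge1$. Suppose also that $P(w)=\sum_{i<D}\alpha_iw^i$ satisfies $|\alpha_i|\le e^D(C_0D)^{i/2}$ and $|f(N)-P(N^{-1/2})|\le(C_0D/N)^{D/2}$ for all $N$. Then, with $C$ depending only on $C_0$, for all $N$,*
$$\Big|f(N)-\sum_{i<J}\alpha_iN^{-i/2}\Big|\le\big(C(D/J)^4\sqrt{J/N}\big)^J.$$

**Lemma 7.** *Along some sequence $N\to\infty$, the family $(S_g)$ converges, with all moments, to a centred Gaussian family $(\Xi_g)$.*

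**Proof of Proposition 2.** Apply Lemma 4 to $\Phi=\prod_i(g_i)_{v_i}$ and average over uniform $v_1,\dots,v_s$. This gives
$$\kappa_NN^{-s/2}\,\mathbb E\prod_iS_{g_i}=\sum_jt_0^jf_j(N),\qquad f_j(N)=\kappa_N\mathbb E\Psi_j.$$
The planted colouring has law $\mu_G$ at every size, so $|f_j(N)|\le C^s$ for *every* $N$.

Let $J\ge s$. By Lemma 5, the function $f_j/C^s$ satisfies the hypotheses of Lemma 6 with $D=\lceil C'B^3(J+j)\rceil$, for a large constant $C'$. With $\delta=1-t_0$, we have $(1+j/J)^{4J}\le(8/\delta)^{4J}e^{\delta j/2}$. Summing over $j$ therefore gives numbers $\beta_i$ with
$$\Big|\kappa_NN^{-s/2}\,\mathbb E\prod_iS_{g_i}-\sum_{i<J}\beta_iN^{-i/2}\Big|\le\big(B^C\sqrt{J/N}\big)^J.\tag{14}$$
The series defining the $\beta_i$ converge, since a polynomial of degree less than $J$ is determined by $J$ of its values.

Lemma 5 with $\psi=1$ gives $\kappa_N=\kappa_\infty+O(N^{-1/2})$. Take $J=s+1$ in (14) and let $N\to\infty$ along the sequence of Lemma 7. We find that $\beta_i=0$ for $i<s$ and $\beta_s=\kappa_\infty\mathbb E\prod_i\Xi_{g_i}$. The cases $J=s$ and $J=s+1$ of (14) now give the two assertions. ◊

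### 7.1 Proof of Lemma 4

Write $\Phi$ as a sum of at most $k^{4s}$ products $\prod_{i,i'}\phi_{ii'}(\sigma^{ii'})$ with $|\phi_{ii'}|\le1$. Multiply all running times by a complex number $z$, and put $K_i^z=\exp(zB_i\mathcal L_i)$. Then $\mathbb E\Phi=h(1)$, where $h$ is the entire function
$$h(z)=\sum\mu_G\Big(\prod_{i=1,2}K_2^z\big(K_1^z\phi_{i1}\cdot K_1^z\phi_{i2}\big)\Big).$$
By Stein's theorem [20, Chapter III], a reversible Markov semigroup is a contraction on $L^p$ for complex times with $|\arg z|<\frac\pi2(1-|1-\frac2p|)$. Using $p=2$, $p=4$ and Hölder's inequality, we get $|h(z)|\le k^{4s}$ for $|\arg z|<\pi/4$.

Let $\psi_j$ be the coefficient of $z^j$ in the total integrand. It involves $j$ applications of generators, distributed among six semigroups, and the factorial weights sum to $6^j/j!$. Expand each generator into its terms $\Pi_u-1$. Such a term vanishes unless its block meets the current set of relevant vertices, and it adds at most $B$ vertices to that set.

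So there are at most $B(s+jB)$ choices at each application. Each choice has supremum norm at most $2B$, including the time factor. Index the choices by $1,\dots,B(s+jB)$, padding with zeros. This writes $\psi_j$ as a combination of functions bounded by $1$, with total coefficient at most
$$k^{4s}\frac{(12B^3(s+j))^j}{j!}\le(ek^4)^s(12eB^3)^j.\tag{15}$$
The blocks of one scale through a given vertex can be found with $2B^2$ queries, by truncated breadth-first searches. Hence each of these functions is an exploration with at most $4B^3(s+j)$ queries.

Put $\delta=1/(120eB^3)$. By (15), $|h(z)|\le2(ek^4)^s$ for $|z|\le5\delta$. Let
$$\chi(t)=\delta\big((1-t)^{-1/4}-1\big),\qquad |t|<1.$$
If $|1-t|^{-1/4}\le4$, then $|\chi(t)|\le5\delta$. Otherwise $|\arg\chi(t)|<\pi/8+\arcsin(1/4)<\pi/4$. Thus $h\circ\chi$ is bounded by $C^s$ on the unit disc, and so are its Taylor coefficients.

These coefficients are $\mu_G(\Psi_j)$, where $\Psi_j=\sum_{i\le j}\psi_i\,[t^j]\chi(t)^i$. Cauchy's estimate on $|t|=1/2$ gives $|[t^j]\chi^i|\le2^j\delta^i$, so (15) yields the required bound on the combination. Finally, $\chi(t_0)=1$ for $1-t_0=(1+1/\delta)^{-4}$. ◊

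### 7.2 Proof of Lemma 5

Let $\xi$ be an independent Gaussian vector with covariance $a|\theta|I$. By (1),
$$\kappa_N\mathbb E\psi=\mathbb E_\xi f_\xi(N),\qquad f_\xi(N)=\mathbb E^\circ\big[\psi\,e^{\mathrm i\langle\xi,m\rangle}\big].$$
Put $w=N^{-1/2}$ and $a'=ak/(k-1)$. Answer each query by revealing all edges of $U$ at the vertex, and consider the transcript without vertex names. Its probability is a product of factors that do not depend on $N$ and of the following factors, where $h$ is the number of vertices seen so far.

* A starting vertex contributes $1-hw^2$ if it is new, and $w^2$ if it equals a specified earlier one.
* The $i$-th distinct query, if it reveals $j$ new edges, contributes $\exp(-a'+a'(i-\frac12)w^2)/j!$.
* A new edge contributes $a'(1-hw^2)$ if its other endpoint is new, $a'w^2$ if that endpoint is a specified seen vertex, and $a'w^2/2$ if the edge is a loop.

Now let $w$ be complex, with $|w|\le R=c(p+|\xi|^2)^{-1/2}$. The transcripts with $j$ edges in total have $h\le p+j$, and their total absolute weight is at most
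$$C^p\frac{p^j}{j!}\big(a'(1+2(p+j)|w|^2)\big)^j\le C^p\frac{(Cp+Cc^2j)^j}{j!}.$$
Given a transcript, the mean of $e^{\mathrm i\langle\xi,m\rangle}$ is
$$\exp\Big(\mathrm iw\sum_{v\text{ seen}}\langle\xi,x_v\rangle\Big)\varphi(w\xi)^{w^{-2}-h},\qquad \varphi(y)=\frac1k\sum_qe^{\mathrm i\langle y,e_q\rangle}.$$
We have $\log\varphi(w\xi)=-w^2|\xi|^2/2+O(|w\xi|^3)$. For small $c$, the expression above is therefore analytic for $|w|\le R$, with modulus at most $2^h$.

Summing over transcripts, we see that $f_\xi$ agrees, whenever $N^{-1/2}\le R$, with a function of $w$ that is analytic and bounded by $C^p$ on this disc. Its Taylor remainder of order $J$ at $w=N^{-1/2}$ is at most $3C^p(2w/R)^J$. For $w\le R/2$ this is Cauchy's estimate. For $w>R/2$ it follows from $|f_\xi(N)|\le1$ and Cauchy's bounds on the coefficients. Average over $\xi$, using $\mathbb E(p+|\xi|^2)^{J/2}\le(C(p+J))^{J/2}$. ◊

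### 7.3 Proof of Lemma 6

We use two classical inequalities [4]. Let $P$ have degree at most $D$, and let $\|P\|$ be its supremum norm on $[0,b]$. The inequalities of Bernstein and of the Markov brothers give, respectively,
$$|P'(w)|\le\frac{D\|P\|}{\sqrt{w(b-w)}},\qquad \frac{\|P^{(i)}\|}{i!}\le\frac{(2D^2/b)^i}{i!^2}\|P\|.\tag{16}$$

Take $b=(64C_0D)^{-1/2}$. On $[0,b]$ we have $|P|\le2e^D$, and at the points $N^{-1/2}$ of this interval we have $|P|\le2$. Put $\tilde P(w)=P(w)(1-w/b)^{2D}$. Then $|\tilde P|\le2$ on $[b/2,b]$.

For $0<w\le b/2$, there is a point $N^{-1/2}$ in $[w-w^3/2,w]$. Bernstein's inequality gives
$$|\tilde P(w)|\le2+\frac{w^3}2\cdot\frac{6D\|\tilde P\|}{\sqrt{wb}}\le2+3Db^2\|\tilde P\|.$$
Hence $\|\tilde P\|\le4$. It follows that $|P|\le4^{J+1}$ on $[0,b']$, where $b'=bJ/(2D)$.

Let $w=N^{-1/2}$ and $X=2D^2w/b'$, and apply the second inequality of (16) on $[0,b']$. If $w\le b'$, Taylor's theorem bounds the required difference by
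$$4^{J+1}X^J/J!^2+(C_0D/N)^{J/2}.$$
If $w>b'$, then $X\ge2J^2$, and the difference is at most
$$1+4^{J+1}\sum_{i<J}X^i/i!^2\le4^{J+2}X^J/J!^2.$$
The lemma follows from $J!\ge(J/e)^J$ and $X/J^2=32\sqrt{C_0}\,(D/J)^{7/2}\sqrt{J/N}$. ◊

### 7.4 Proof of Lemma 7

In this proof only, constants may also depend on the scales and on $s$. We first work under $\mathcal P^\circ_{N,a}$. We allow $g_v$ to depend on the initial colour as well, so that the coordinates of $m(\sigma)$ are among the $S_g$.

A coloured ball of radius $\rho$ can be coupled with the corresponding tree, with failure probability at most $C^\rho/N$. Lemma 3, with $\rho$ a small multiple of $\log N$ and $\lambda$ large, gives $\mathbb E^\circ g_v=\bar g+o(N^{-1/2})$.

Let $s\ge2$, let $X_i=(g_i)_{v_i}$, and let $\omega=e^{2\pi\mathrm i/s}$. Take $s$ independent copies of the entire system on $[N]$. The joint cumulant of $X_1,\dots,X_s$ equals
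$$\frac1s\,\mathbb E\prod_{i=1}^s\Big(\sum_{j=1}^s\omega^jX_i^{(j)}\Big).\tag{17}$$
This standard identity holds because all lower-order cumulants of the bracketed sums vanish.

Condition on the union $U^*$ of the $s$ copies of $U$. The copy indices of its edges are independent and uniform. Let $\rho\in\{-1,0,\dots,\infty\}$ be maximal such that $v_1,\dots,v_s$ split into two nonempty groups with disjoint $\rho$-neighbourhoods in $U^*$.

By Lemma 3, we may replace each $X_i^{(j)}$ by a function of the data of copy $j$ within distance $\rho$ of $v_i$. The error is $O(\lambda^{-\rho})$, for any fixed $\lambda$. Now shift the copy indices cyclically in the neighbourhood of the first group. This preserves the conditional law and multiplies the product in (17) by a root of unity other than $1$. So the conditional expectation of the modified product is zero.

For uniform $v_1,\dots,v_s$, a given finite value of $\rho$ has probability at most $C^{\rho+2}N^{1-s}$, since all $v_i$ must then be within distance $2s(\rho+1)$ of $v_1$. Taking $\lambda$ large, we find that the average of (17) is $O(N^{1-s})$. Hence the joint cumulants of order $s$ of the $S_g$ are $O(N^{1-s/2})$.

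The functions $g$ form a finite-dimensional space, so the covariances converge along a subsequence. Along it, $(S_g)$ converges with all moments to a centred Gaussian family. Reweighting by the bounded Gaussian factor in (1) preserves this conclusion. ◊

## 8 Proof of Proposition 3

Fix $\gamma$ with $\theta^2<\gamma<\min(1,1/d)$. Note that $y_\ell(T)=\mathbb E\big|\mathbb E[x_o\mid\text{colours at level }\ell]\big|^2\le k-1$.

**Lemma 8.** *There are constants $\delta_0\in(0,1)$ and $\nu>1$ such that the following hold.*

*(a) Let $z_1\ge z_2\ge\cdots$ be the values of $y_{\ell-1}$ on the subtrees of the children of the root. If $\sum_{i\ge2}z_i\le\delta_0$, then $y_\ell(T)\le\gamma\sum_iz_i$.*

*(b) For large $\ell$, we have $\Pr[y_\ell(T_a)>\nu^{-\ell}]\le\exp(-\nu^\ell)$.*

A *cell* consists of a vertex whose level is a multiple of $\ell$, together with its descendants for $\ell$ generations. For $u$ in a cell, let ${\rm wt}(u)=\sum_v\gamma^{{\rm dist}(u,v)}$, where the sum is over $u$ and its descendants in that cell. A cell is *good* if its value of $y_\ell$ is at most $\nu^{-\ell}$ and all its weights are at most $\nu^{\ell/2}$.

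The weights have a uniformly bounded exponential moment. Indeed, let $u_j=\mathbb Ee^{t\,{\rm wt}}-1$ for the root of a tree with $j$ generations. By convexity, $u_{j+1}\le\exp(t+d\gamma u_j)-1$, and this keeps $u_j$ bounded when $t>0$ is small. With Lemma 8(b) and a union bound, the probability $\beta$ that a cell is bad satisfies $\beta\le\exp(-c\nu^{\ell/2})$.

We now fix $A=\lceil\nu/\gamma\rceil^{11}$. Then $\beta\le\exp(-B^c)$ for large $\ell$. A good cell has at most $(\nu/\gamma)^\ell$ vertices, and a ball of radius $4\ell+1$ lies within ten generations of cells below a single vertex. Thus, in a tree made of good cells, every vertex is active.

**Lemma 9.** *Let $\ell$ be large, and let $T$ be a tree truncated at a multiple of $\ell$, all of whose cells are good. Then ${\rm Var}_{\mu_T}(f)\le4\sum_u\mu_T\big((f-\Pi_uf)^2\big)$ for every $f$.*

**Proof of Proposition 3.** Let $\mathcal E$ be the event that all cells rooted in $T^\rho$ are good. A union bound and Cauchy–Schwarz give $\mathbb E[|T^\rho|;\mathcal E^c]\le C^{\rho+1}\sqrt\beta$, which is within the stated errors. We condition on these cells and assume $\mathcal E$. Then $s=|T^\rho|\le A^\rho B$.

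For (b), apply Lemma 9 to the tree formed by these cells. For all vectors $\alpha_v$, it gives
$$\mu_T\Big(\big(\textstyle\sum_{v\in T^\rho}\langle\alpha_v,x_v\rangle\big)^2\Big)\le4kB^2\sum_v|\alpha_v|^2.$$
Part (b) is the dual inequality.

For (a), fix $v$ and put $f=(f_v-\mu_T(f_v))/2$. By Lemma 3, it suffices to prove a bound that is uniform over truncations of $T$ at large multiples of $\ell$.

Bad cells may occur below the conditioned part. Change the law of the tree so that each remaining cell is bad with probability $t\in[0,1]$, keeping the conditional laws of good and bad cells. Put $V(t)=\mathbb E_t\,\mu_T((Kf)^2)$. We need to bound $V(\beta)$, and Lemma 9 gives $V(0)\le e^{-B/2}$.

Apply Lemma 4 to $\Phi=f(\sigma^1)f(\sigma^2)$, with only the two runs at scale $\ell$. Each query meets at most one new cell, and the colouring of an explored subtree is uniform whatever lies below it. Hence $\mathbb E_t\mu_T(\Psi_j)$ is a polynomial in $t$ of degree at most $4B^3(s+j)$.

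Truncating the series at $j=sB^C$ shows that $V$ is within $e^{-B}$ of a polynomial of degree at most $sB^{C'}$, throughout $[0,1]$. This polynomial is bounded by $2$ there. The second inequality of (16) now gives
$$V(\beta)\le e^{-B/2}+2e^{-B}+4s^2B^{2C'}\beta.$$
Summing over the $s$ choices of $v$ proves (a). ◊

### 8.1 Proof of Lemma 8

(a) Let $u_i$ be the conditional mean of $x$ at the $i$-th child, given the level-$\ell$ colours below that child. Take expectations under the product of the marginal laws of these boundary colourings. By symmetry, the $u_i$ are independent and centred, with covariance $z_iI/(k-1)$.

Given root colour $q$, the boundary has density $P_q=\prod_i(1+\theta\langle u_i,e_q\rangle)$. Put
$$\bar P=\frac1k\sum_qP_q,\qquad V=\frac1k\sum_q(P_q-\bar P)^2\le(k-1)\bar P^2.$$
Then $y_\ell=\mathbb E[V/\bar P]$. Let $S=\sum_iz_i\le k$ and $S_2=\sum_{i<j}z_iz_j\le\delta_0S$. The identity
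$$\mathbb EP_qP_{q'}=\prod_i\Big(1+\frac{\theta^2z_i\langle e_q,e_{q'}\rangle}{k-1}\Big)$$
gives $\mathbb EV=\theta^2S+O(S_2)$ and $\mathbb E(\bar P-1)^2=O(S_2)$. Splitting according to whether $\bar P\ge1-\delta$, we obtain
$$y_\ell\le\frac{\theta^2S+CS_2}{1-\delta}+\frac{CS_2}{\delta^2}.$$
Choose first $\delta$, and then $\delta_0$, sufficiently small.

(b) By monotonicity we may take $a=d$. Put $\delta_1=\gamma\delta_0/2$ and
$$h(y)=\min\{y/\delta_1,(y/\delta_1)^\alpha\},$$
with $\alpha\in(0,1)$ so small that $h(k)\le2$. The function $h$ is increasing and subadditive. We claim that, on every tree,
$$h(y_\ell)\le\sum_ih(\gamma z_i).\tag{18}$$
If $\sum_{i\ge2}z_i\le\delta_0$, this follows from (a). Otherwise the $z_i$ with even index and those with odd index each sum to at least $\delta_0/2$. The right-hand side is then at least $2h(\delta_1)=2$.

Choose $\nu>1$ with $\nu^3\gamma^\alpha<1$ and $\nu^3\gamma d<1$. For all sufficiently large $\lambda$ and all $y\ge0$,
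$$e^{\nu^3\lambda h(\gamma y)}-1\le\nu^3\gamma\big(e^{\lambda h(y)}-1\big).$$
For $y\le\delta_1$ this is convexity. For $y>\delta_1$, use $h(\gamma y)\le\gamma^\alpha h(y)$ and $h(y)\ge1$.

Let $U_\ell(\lambda)=\mathbb Ee^{\lambda h(y_\ell)}-1$. By (18) and the Poisson offspring law,
$$U_{\ell+1}(\nu^3\lambda)\le\exp\big(\nu^3\gamma d\,U_\ell(\lambda)\big)-1.$$
The right-hand side is at most $U_\ell(\lambda)$ once $U_\ell(\lambda)$ is small. For a fixed large $\lambda$, non-reconstruction gives $U_\ell(\lambda)\to0$, which starts the induction. Thus $\mathbb E\exp(c\nu^{3\ell}h(y_\ell))\le2$ for large $\ell$, and Markov's inequality proves (b). ◊

### 8.2 Proof of Lemma 9

Let $T_u$ be the subtree rooted at $u$. Apply Lemma 8(a) upwards through a cell, starting from the roots of the next cells. It shows that the value of $y$ at $u$, measured from the bottom level of those next cells, is at most $\nu^{-\ell}{\rm wt}(u)$. The hypothesis of Lemma 8(a) holds at each step because $\nu^{-\ell/2}\le\gamma\delta_0$. Since $y_j$ decreases in $j$,
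$$y_{2\ell}(T_u)\le\nu^{-\ell/2}\quad\text{for every }u.\tag{19}$$

Work in $L^2(\mu_T)$. Let $E_u^j$ be the conditional expectation that averages over the vertices of $T_u$ at distance at least $j$ from $u$. Put $V_u=\|(E_u^1-E_u^0)f\|^2$.

We have $E_u^j=\prod_vE_v^0$ and $E_u^{j+1}=\prod_vE_v^1$, where $v$ runs over the descendants of $u$ at distance $j$. These projections commute, and so
$$\|(E_u^{j+1}-E_u^j)f\|^2\le\sum_vV_v.\tag{20}$$
In particular, ${\rm Var}(f)\le\sum_uV_u$.

Fix $u$ and put $g=(E_u^1-E_u^0)f$. Let $\Pi$ average over the vertices of $T_u$ at distance less than $2\ell$ from $u$. Given the colours outside $T_u$, the function $g$ is a centred function of $\sigma_u$, which is uniform on $k-1$ or $k$ colours.

By (19), for each colour of $u$, the law of level $2\ell$ of $T_u$ is within $\nu^{-\ell/4}$ in $\ell^1$ of its average over all colours. Under the conditioning, the mean of $|\Pi g|$ is therefore at most $\nu^{-\ell/4}\max|g|$. Also $|\Pi g|\le\max|g|$, and $\max g^2$ is at most $k$ times the mean of $g^2$. Hence
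$$\|\Pi g\|^2\le\delta\|g\|^2,\qquad \delta=k\nu^{-\ell/4}.$$

The function $\Pi g$ is fixed by $E_u^{2\ell+1}$ and annihilated by $E_u^0$, so
$$V_u=\langle g,f-\Pi f\rangle+\langle\Pi g,(E_u^{2\ell+1}-E_u^0)f\rangle.$$
The vertices averaged by $\Pi$ lie in the block of $u$. By (20) and Cauchy–Schwarz,
$$V_u\le2\|f-\Pi_uf\|^2+2\delta\sum_{v\in T_u,\ {\rm dist}(u,v)\le2\ell}V_v.$$
Sum over $u$. Each $V_v$ occurs at most $2\ell+1$ times on the right, and $2\delta(2\ell+1)\le1/2$ for large $\ell$. ◊

## 9 The rest of the proofs

### 9.1 Theorem 4, Proposition 1 and Lemma 1

Given $\sigma$, let $G$ and $H$ be independent Poisson multigraphs with respective intensities
$$\frac a{2n}(1+\alpha\langle x_u,x_v\rangle),\qquad \frac b{2n}(1+\alpha'\langle x_u,x_v\rangle).$$
We need the cases $(\alpha,\alpha')=(0,0),(\theta,0),(\theta,1)$, with $\sigma$ distributed as in $\mathcal P_{n,a}$. Let $X_{l,i}$ count the short cycles of $G\cup H$ that have length $l$ and exactly $i$ edges in $G$.

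**Lemma 10.** *For small $c_0$, the counts $(X_{l,i})$ are within $n^{-1/3}$ in total variation of independent Poisson variables with means*
$$\lambda_{l,i}\big(1+(k-1)\alpha^i\alpha'^{\,l-i}\big),\qquad \lambda_{l,i}=\frac1{2l}\binom lia^ib^{l-i}.$$
*The short cycles are edge-disjoint with probability at least $1-n^{-1/3}$.*

**Proof.** By (1) and Hoeffding's inequality, $|m(\sigma)|\le\log n$ except with probability $1/n$. Condition on such a $\sigma$. The $k\times k$ matrix $k^{-1}(1+\alpha\langle e_q,e_{q'}\rangle)$ has eigenvalue $1$ on the constants and eigenvalue $\alpha$ on their orthogonal complement. Taking traces around a cycle gives the stated means, up to an error $C^Ln^{-1/2}\log n$.

By the Chen–Stein theorem [2], the error in the joint Poisson approximation is at most a constant times the sum of two quantities. One is the expected number of pairs of distinct short cycles that share an edge. The other is the sum of the products of the probabilities of potential short cycles that share an edge. Both are at most $C^L/n$; for the first, note that the union of the two cycles has more edges than vertices. Now choose $c_0$ small. ◊

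**Lemma 11.** *Let $\pi_0,\pi_1$ be finite products of Poisson laws with means $\lambda_t$ and $\lambda_t(1+\delta_t)$, where $\delta_t\in\{-1\}\cup[-\frac12,k]$ and $\sum_t\lambda_t\delta_t^2\le C$. Let $f\ge0$ and $X=(X_t)$ be random variables under a law $\mathbb P$, and put $f^*=\prod_t(1+\delta_t)^{X_t}e^{-\lambda_t\delta_t}$. Suppose that the laws of $X$ under $\mathbb P$ and $f\mathbb P$ are within $\varepsilon\le1$ in $\ell^1$ of $\pi_0$ and $\pi_1$, and that*
$$\mathbb Ef^2\le\exp\Big(\sum_t\lambda_t\delta_t^2\Big)+\varepsilon.$$
*Then $\mathbb P[f^*>u]+\mathbb P[0<f^*<1/u]\le C/u+\varepsilon$ for $u\ge1$; this uses only the approximation by $\pi_0$. Moreover, if $X$ is $\mathcal F$-measurable, then with probability $1-O(\varepsilon^c)$ either $f^*=0$ or $\mathbb E[\,|f-f^*|\mid\mathcal F]\le\varepsilon^cf^*$.*

**Proof.** Under $\pi_0$, the function $f^*$ is the density of $\pi_1$, and its second moment is $\exp(\sum\lambda_t\delta_t^2)$. The Poisson generating function bounds the means of $(f^*)^3$ and of $\mathbf 1\{f^*>0\}/f^*$ by $\exp(C\sum\lambda_t\delta_t^2)$. This gives the tail bound.

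Put $u=\varepsilon^{-1/3}$ and $\hat f=\min(f^*,u)$. Expanding the square and using the three hypotheses, we get
$$\mathbb E(f-\hat f)^2\le\pi_0\big((f^*-\hat f)^2\big)+\varepsilon(1+u)^2\le C\varepsilon^{1/3}.$$
Outside an event of probability $O(\varepsilon^{1/24})$, we therefore have $\hat f=f^*$, $f^*\notin(0,\varepsilon^{1/24})$ and $\mathbb E[|f-\hat f|\mid\mathcal F]\le\varepsilon^{1/12}$. ◊

**Proof of Theorem 4.** Apply Lemma 11 under $\mathcal P_{n,a}\times\mathcal G(n,b)$, with $f=W$, the counts $X_{l,i}$ for $i<l$, and $\delta_{l,i}=(k-1)\theta^i$. Then $f^*=W^*$.

Since $\mu_G(W)=\mu_G(F_H)$, weighting by $W$ changes the law of $(G,H)$ from the case $(\theta,0)$ of Lemma 10 to the case $(\theta,1)$. Also,
$$\sum\lambda_{l,i}\delta_{l,i}^2=\frac{(k-1)^2}2\sum_{l\le L}\frac{(a\theta^2+b)^l-(a\theta^2)^l}l=-\frac{(k-1)^2}2\log\Big(1-\frac b{1-a\theta^2}\Big)+O(n^{-c}).$$
So (2) and Theorem 3 supply the second-moment hypothesis with $\varepsilon=n^{-c}$. They also give $\mathbb E\mu_G(W^2)\le2$.

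Take $\mathcal F$ to be generated by $(G,H)$. If $W^*=0$, some cycle of $G\cup H$ has exactly one edge in $G$. Then $F_H$ vanishes on all proper colourings of $G$, and (3) holds trivially. ◊

**Proof of Proposition 1.** Call $(\sigma,\tau)$ *balanced* if $|m(\sigma)|$, $|m(\tau)|$ and $|Y(\sigma,\tau)|$ are all at most $n^{1/20}$. Let $\mathcal T$ be the event that $G$ is colourable and that two independent samples from $\mu_G$ are balanced with probability at least $1-1/n$.

Under the planted law, (2) and Theorem 4 with $b=\eta d$ give
$$\mathbb E\,\mu_G^{\otimes2}\big(e^{b|Y|^2/2}\big)=\mathbb E\,\mu_G(W)^2\le2.$$
Together with Hoeffding's inequality for $m$, this shows that $\mathcal P_{n,a}(\mathcal T^c)\le1/n$.

Under $\mathcal G(n,a)$, put $f=Z(G)\mathbf 1_{\mathcal T}/\kappa_n$. With $\sigma,\tau$ independent and uniform in $[k]^n$,
$$\mathbb Ef^2\le\frac{1+O(1/n)}{\kappa_n^2}\,\mathbb E\Big[\exp\Big(\frac a2\big(\theta|m(\sigma)|^2+\theta|m(\tau)|^2+\theta^2|Y|^2\big)\Big);\text{ balanced}\Big].$$
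The entries of $(m(\sigma),m(\tau),Y)$ are orthonormal coordinates for the standardised $k\times k$ table of colour counts. On the balanced region, Stirling's formula lets us replace the lattice sum by a standard Gaussian integral, with relative error $O(n^{-1/4})$. The same applies to $\kappa_n$. Hence
$$\mathbb Ef^2\le(1-a\theta^2)^{-(k-1)^2/2}+O(n^{-1/4}).$$

Apply Lemma 11 to the counts $X_{l,l}$, with $\delta_l=(k-1)\theta^l$ and the cases $(0,0)$ and $(\theta,0)$ of Lemma 10. Then $f^*=Z^*(G)$, and $\exp(\sum_l\lambda_{l,l}\delta_l^2)$ matches the last bound up to $n^{-c}$. If $f$ is within a factor $1\pm n^{-c}$ of $Z^*>0$, then $\mathcal T$ holds. If $Z^*=0$, then $G$ has a loop and $Z=0$.

This proves (4) under $\mathcal G(n,a)$. The planted probability of an event $\mathcal B$ is at most $1/n+(\mathbb Ef^2\Pr[\mathcal B])^{1/2}$, which gives the planted statement. ◊

**Proof of Lemma 1.** The bound on $Z^*$ is the tail bound of Lemma 11, and edge-disjointness is part of Lemma 10. Under the approximating Poisson law, $\exp(\sum_l\theta^{2l}X_{l,l})$ has bounded mean, because $d\theta^2<1$. Markov's inequality finishes the proof. ◊

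### 9.2 Lemma 2

Since $d_{i+1}\theta+b_i=d_i\theta$, the exponential factors in $D_j$ cancel. What remains is a product over the short cycles of $G$. The factors of different cycles are independent under $Q$, because the cycles are edge-disjoint.

Consider a cycle of length $l\ge3$ with $p\ge1$ pending edges. Its factor changes only in a round in which all $p$ edges are tried. If $p'$ of them are refused, the factor is multiplied by $1+(k-1)\theta^{l-p'}$. For $p'\sim{\rm Bin}(p,1/k)$, we have $\mathbb E\theta^{-p'}=0$ and $\mathbb E\theta^{-2p'}=(k-1)^p$. So the multiplier in one round has mean $1$ and second moment $1+\varepsilon_p$, where
$$\varepsilon_p=\eta^p(k-1)^{p+2}\theta^{2l}.$$

The outcomes that leave all $p$ edges pending contribute at most $1-\eta/4$ to this second moment. Indeed, for $p=1$ they contribute at most $1-\eta+9\eta/(4k)$, and for $p\ge2$ at most $(1-2\eta/3)^2+\eta^2$.

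Let $U_p=\prod_{i=1}^p(1+4\varepsilon_i/\eta)$. Then
$$(1-\eta/4)U_p+(\eta/4+\varepsilon_p)U_{p-1}=U_p.$$
By induction on the number of rounds, the product of the multipliers, starting from $p$ pending edges, has second moment at most $U_p$. Finally, $U_l\le\exp(8k^3\theta^{2l})$, because $\eta(k-1)\le1/2$. ◊

### 9.3 Lemma 3

Trace the colour of $v$ backwards in time. A *chain* is a sequence of updates at decreasing times, in which the first block contains $v$ and each later block meets the preceding block or its neighbours. There are at most $B^2$ choices for each block, and the total running time is at most $2B$. Thus the expected number of chains of length $j$ is at most
$$(2B^3)^j/j!\le(6B^3/j)^j.$$
Take $j=\lfloor\rho/(10\ell)\rfloor$. If there is no chain of length $j$, all relevant updates and activity tests lie within distance $\rho$ of $v$. The displayed bound is at most $\lambda^{-\rho}$ once $j\ge6B^3\lambda^{20\ell}$, and this holds for $\rho\ge B^{C_\lambda}$. ◊
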